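\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}_s}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Regularity of stationary nonlocal minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the boundary of every critical point of the fractional perimeter is smooth outside a closed set of codimension at least two, and that this bound is optimal. No minimality or stability is assumed. To this end we show that critical points are viscosity solutions, and we adapt a comparison argument of Figalli and Valdinoci \cite{FV} to obtain a nonlocal version of Allard's theorem.
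\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $s\in(0,1)$. This paper concerns the regularity of arbitrary critical points of the $s$-perimeter in $\R^n$. We start with the definitions.

Put $K(z):=|z|^{-n-s}$ and $L(A,B):=\iint_{A\times B}K(x-y)\,dx\,dy$. Following \cite{CRS}, the ``$s$-perimeter'' of a measurable set $E$ in a bounded open set $U$ is
$$\Per(E,U):=L(E\cap U,E^c)+L(E\setminus U,U\setminus E).$$
We call $E$ ``stationary'' in an open set $\Omega$ if, for every open $U\Subset\Omega$, we have $\Per(E,U)<\infty$ and
$$\frac{d}{dt}\Big|_{t=0}\Per(\Phi_t(E),U)=0$$
whenever $\Phi_t$ is the flow of a vector field in $C^\infty_c(U;\R^n)$.

Null sets play no role. We let $E^+$ be the closed set of points $x$ such that $|E\cap B_r(x)|>0$ for all $r>0$, and we put $E^-:=(E^c)^+$ and $\partial E:=E^+\cap E^-$. A point of $\partial E\cap\Omega$ is ``regular'' if near it $E$ agrees, up to a rotation and a null set, with the subgraph of a $C^\infty$ function. The other points of $\partial E\cap\Omega$ form the relatively closed set $\Sing E$.

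The $s$-mean curvature is the limit as $\rho\searrow0$ of
$$H_\rho[E](x):=\int_{|y-x|>\rho}\big(1-2\chi_E(y)\big)K(x-y)\,dy .$$
We call $E$ a ``viscosity solution'' in $\Omega$ if the following holds for every $x\in\partial E\cap\Omega$ and every open ball $B$ with $x\in\partial B$:
\begin{equation}\label{visc}
\begin{aligned}
|B\cap E|=0\ &\Longrightarrow\ \limsup_{\rho\searrow0}H_\rho[E](x)\le0,\\
|B\setminus E|=0\ &\Longrightarrow\ \liminf_{\rho\searrow0}H_\rho[E](x)\ge0 .
\end{aligned}
\end{equation}

Minimizers are viscosity solutions, and are smooth outside a set of dimension at most $n-3$, see \cite{CRS,SV,BFV}. For recent work on almost minimizers, stable cones and singular minimizers, see \cite{DSVV,DSTV,dPW,P}. Much less is known about stationary sets. Millot, Sire and Wang \cite{MSW} proved a monotonicity formula and a compactness theorem for them, and showed that their boundaries have Minkowski codimension one. Wang, Wei and Wu \cite{WWW} obtained optimal perimeter estimates. We are not aware of an earlier result that gives regular points for a general stationary set.

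The first obstacle is the Euler--Lagrange equation itself. In \cite{CRS} it is obtained by adding a small set to $E$, or removing one, and stationarity says nothing about such competitors. For interfaces that arise as limits of solutions of the fractional Allen--Cahn equation one can work with the approximating equation, as in \cite{CFS}, but a general stationary set comes with no approximation. Our first result removes this obstacle.

\begin{theorem}\label{T1}
If $E$ is stationary in $\Omega$, then $E$ is a viscosity solution in $\Omega$.
\end{theorem}

The second result is the counterpart of Allard's theorem \cite{A}. It needs no bound on the energy or on the density.

\begin{theorem}\label{T2}
There is $\eps_0=\eps_0(n,s)>0$ with the following property. Let $E$ be stationary in $B_1$, and suppose that, up to null sets,
\begin{equation}\label{flat}
\{x_n<-\eps_0\}\cap B_1\subseteq E\cap B_1\subseteq\{x_n<\eps_0\}.
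\end{equation}
Then every point of $\partial E\cap B_{1/2}$ is regular, and $E$ minimizes the $s$-perimeter in a neighborhood of it.
\end{theorem}

Together with the blow-up analysis of \cite{MSW}, this gives our main result.

\begin{theorem}\label{T3}
If $E$ is stationary in $\Omega\subseteq\R^n$, then $\Sing E$ has Hausdorff dimension at most $n-2$. If $n=2$, it is locally finite in $\Omega$.
\end{theorem}

The bound is attained, for all $n$ and $s$, by $\{x_1x_2>0\}$. For stationary varifolds, Allard's theorem alone gives no such bound, because it does not apply at flat points of higher multiplicity.

The guiding idea comes from the proof by Figalli and Valdinoci \cite{FV} that Lipschitz minimizers are smooth. They slide a slightly bent translate of the surface until it touches the surface. At the contact point the bending changes the curvature by a small amount, whereas the gap between the two sets contributes a definite amount, because the equation is nonlocal. In \cite{FV} the contact takes place where the surface is already known to be smooth. Here no such point is available, and we carry out the comparison in two different ways.

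For Theorem~\ref{T1} we do it in integrated form. We cut off a small cap of $E$ with a bent hyperplane and stretch the cap. (Testing stationarity on a cap goes back to Solomon and White \cite{SW} in the case of varifolds.) The main new point is Lemma~\ref{L1}: for an arbitrary set, the force across a flat hyperplane is attractive. It implies that only the bending can work against the contribution of the distant part of $E$, and the cost of bending is a small multiple of the volume of the cap. The lemma uses reflection positivity of the Riesz kernel, a classical property for which we refer to Frank and Lieb \cite{FL}.

For Theorem~\ref{T2} we compare $E$ with bent translates of itself, and prove that it is a Lipschitz graph. The theorem of \cite{FV} then gives smoothness. Bending by balls of variable radius, and improving monotonicity one scale at a time, are devices of Caffarelli \cite{C1,C2} from free boundary theory. Once Theorem~\ref{T1} is known, one could also use the improvement of flatness of \cite{CRS}, in the version for viscosity solutions due to Moy \cite{M}. Our argument is direct and involves no linearization.

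Section~\ref{S2} contains the estimates on caps, and Section~\ref{S3} deals with Lipschitz solutions. Theorems~\ref{T1}, \ref{T2} and~\ref{T3} are proved in Sections~\ref{S4}, \ref{S5} and~\ref{S6}.

\section{Technical lemmata on caps}\label{S2}

We write $x=(x',x_n)$ and $\R^n_+=\{x_n>0\}$. Unless otherwise stated, $C$ and $c$ are positive constants depending only on $n$ and $s$. For $\mu>0$ and $u>0$ let
$$K_\mu(z):=K(z',|z_n|+\mu),\qquad \kappa(z',u):=-\partial_uK_\mu(z',u)>0 .$$
The kernel $K_\mu$ is even and Lipschitz, it belongs to $W^{1,1}(\R^n)$, and $K_\mu+|z||\nabla K_\mu|\le CK$.

In the first lemma, $p$ stands for the trace of a set on a hyperplane, and $a$, $b$ for its parts above and below the hyperplane.

\begin{lemma}\label{L1}
Let $p:\R^{n-1}\to\{0,1\}$, $a,b:\R^n_+\to\{0,1\}$ and $\omega:\R^{n-1}\to[0,2]$ be measurable, with $p$ and $a$ vanishing for $|x'|\ge1$. For $X=(x',t)$ and $Y=(y',t')$ in $\R^n_+$, let
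$$dm:=\kappa(x'-y',t+t')\,\omega(x')\,\omega(y')\,dX\,dY .$$
Then
\begin{equation}\label{force}
\iint\Big[\big(p(x')-p(y')\big)^2+2\big(a(X)-p(x')\big)\big(b(Y)-p(y')\big)\Big]\,dm\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The measure $m$ is nonnegative and symmetric in $(X,Y)$. It is finite on the set where $|x'|<1$ or $|y'|<1$, and all the integrands below vanish outside this set.

The Fourier transform of $K(\cdot,u)$ in $z'$ is a multiple of the Bessel function $(|\xi|/u)^{\nu}\mathrm K_\nu(|\xi|u)$ with $\nu=(1+s)/2$, that is, it equals
$$c\int_{|\xi|}^\infty e^{-\lambda u}(\lambda^2-|\xi|^2)^{s/2}\,d\lambda .$$
Hence, if $g$ is bounded with bounded support in $\R^n_+$, and the hat denotes the transform in $x'$,
\begin{equation}\label{RP}
\iint g(X)g(Y)\,dm=c\int_{\R^{n-1}}\int_{|\xi|}^\infty\lambda e^{-\lambda\mu}(\lambda^2-|\xi|^2)^{s/2}
\Big|\int_0^\infty e^{-\lambda t}\,\widehat{\omega g}(\xi,t)\,dt\Big|^2d\lambda\,d\xi\ge0 .
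\end{equation}
By dominated convergence, the left side is nonnegative for every bounded $g$ that vanishes for $|x'|\ge1$.

Now let
$$\sigma(X):=1-2p(x'),\qquad \alpha(X):=|a(X)-p(x')|,\qquad\beta(X):=|b(X)-p(x')| .$$
Then $a-p=\sigma\alpha$ and $b-p=\sigma\beta$. Put $S:=\sigma(X)\sigma(Y)\in\{-1,1\}$. After symmetrization in $(X,Y)$, the bracket in \eqref{force} becomes
$$\frac{1-S}2+S\big(\alpha(X)\beta(Y)+\alpha(Y)\beta(X)\big).$$
For $i,j\in\{0,1\}$ we have $i+j=\max\{i,j\}+ij$. So, with $g:=\sigma\alpha\beta$, the last expression equals
$$\Big[\frac{1-S}2+S\max\big\{\alpha(X)\beta(Y),\,\alpha(Y)\beta(X)\big\}\Big]+g(X)g(Y).$$
The term in square brackets is nonnegative both when $S=1$ and when $S=-1$. The other term has nonnegative integral by \eqref{RP}.
\end{proof}

Next we estimate the change of energy when a cap is stretched. The bending of the cutting hyperplane will be encoded in a weight $w$. We set
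$$W(x,y):=w(x)w(y)K(x-y),\qquad L_w(A,B):=\iint_{A\times B}W,$$
and $P_w(A):=L_w(A,A^c)$, $P(A):=L(A,A^c)$.

\begin{proposition}\label{P1}
There is $\theta_0=\theta_0(n,s)>0$ such that the following holds for $\theta\le\theta_0$. Let $w\in C^1(\R^n)$, with $|\nabla w|\le\theta$ and $w=1$ outside $B_3$. Let $F$ be a measurable set such that $A:=F\cap\R^n_+$ is contained in $B_1$ and $P(A)<\infty$. For $\tau\in[0,1]$ put $A^\tau:=F\cap\{x_n>\tau\}$, let $A^\tau_\lambda$ be the image of $A^\tau$ under $x\mapsto(x',\tau+\lambda(x_n-\tau))$, and define
$$D(\tau):=\frac{d}{d\lambda}\Big|_{\lambda=1}\Big[P_w(A^\tau_\lambda)-2L_w(A^\tau_\lambda,F\setminus A^\tau)\Big].$$
Then
\begin{align}
D(\tau)&\ge\frac{1-s}2\,P(A^\tau)-C\int_{A^\tau}(x_n-\tau)^{-s}\,dx,\label{cap1}\\
D(0)&\ge-C\theta\Big(|A|+\int_0^1P(A^\tau)\,d\tau\Big).\label{cap2}
\end{align}
\end{proposition}

\begin{proof}
Note that $|w-1|\le C\theta\le1/2$ and $P(A^\tau)\le P(A)+C\int_{A^\tau}(x_n-\tau)^{-s}dx<\infty$. Write $z=x-y$. Changing variables and differentiating under the integral sign, we get
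\begin{equation}\label{Dform}
\begin{split}
D(\tau)={}&\iint_{A^\tau\times(A^\tau)^c}\big[2W+(x_n-\tau)\partial_{x_n}W+(y_n-\tau)\partial_{y_n}W\big]\\
&-2\iint_{A^\tau\times(F\setminus A^\tau)}\partial_{x_n}\big((x_n-\tau)W\big).
\end{split}
\end{equation}
Both integrands are bounded by $CK(z)$; for the second one we use that $0<x_n-\tau\le|z|$.

\smallskip
\emph{Proof of \eqref{cap1}.} The second integral in \eqref{Dform} is at most $C\int_{A^\tau}(x_n-\tau)^{-s}dx$ in absolute value. The first one differs from its value for $w\equiv1$ by at most $C\theta P(A^\tau)$. By Plancherel's theorem, with the hat now denoting the transform in all variables,
$$P(A^\tau_\lambda)=c\lambda\int\big(|\xi'|^2+\lambda^{-2}\xi_n^2\big)^{s/2}|\widehat{\chi_{A^\tau}}|^2\,d\xi .$$
So the value for $w\equiv1$ is
$$c\int|\xi|^s\Big(1-s\frac{\xi_n^2}{|\xi|^2}\Big)|\widehat{\chi_{A^\tau}}|^2\,d\xi\ge(1-s)P(A^\tau).$$
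This gives \eqref{cap1} if $\theta_0$ is small.

\smallskip
\emph{Proof of \eqref{cap2}.} Define $W_\mu$ and $D_\mu$ with $K_\mu$ in place of $K$. By \eqref{Dform} and dominated convergence, $D_\mu(0)\to D(0)$ as $\mu\searrow0$. So it suffices to prove \eqref{cap2} for $D_\mu(0)$, with $C$ independent of $\mu$.

Let $V(x):=\int W_\mu(x,y)(1-2\chi_F(y))\,dy$. Since $K_\mu\in W^{1,1}$, we can write the $\mu$-version of $P_w(A_\lambda)$ as $\int_{A_\lambda}\int_{\R^n}W_\mu-\int_{A_\lambda}\int_{A_\lambda}W_\mu$, where $A_\lambda:=A^0_\lambda$. Differentiating, we find
\begin{equation}\label{slices}
D_\mu(0)=\int_A\partial_n(x_nV)\,dx=\int_0^1\mathcal F(\tau)\,d\tau,
\end{equation}
where
$$\mathcal F(\tau):=\int_{\R^{n-1}}\chi_F(x',\tau)V(x',\tau)\,dx'+\int_{A^\tau}\partial_nV\,dx .$$
Fix $\tau$, let $\Pi_\tau:=\{(x,y):x_n>\tau>y_n\}$, and on $\Pi_\tau$ abbreviate
$$a=\chi_F(x),\qquad b=\chi_F(y),\qquad p=\chi_F(x',\tau),\qquad q=\chi_F(y',\tau).$$
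We express $\mathcal F(\tau)$ as an integral over $\Pi_\tau$ by means of the identities
\begin{equation}\label{FTC}
\begin{aligned}
W_\mu((x',\tau),y)&=-\int_\tau^\infty\partial_{x_n}W_\mu\,dx_n,\\
W_\mu(x,(y',\tau))&=\int_{-\infty}^\tau\partial_{y_n}W_\mu\,dy_n=-\int_\tau^\infty\partial_{y_n}W_\mu\,dy_n .
\end{aligned}
\end{equation}
Split the integral defining $V$ at height $\tau$, and exchange the names of the two variables in the upper part. The first term of $\mathcal F(\tau)$ then becomes
$$\iint_{\Pi_\tau}\big[-p(1-2b)\,\partial_{x_n}W_\mu+q(1-2a)\,\partial_{y_n}W_\mu\big].$$
The second term is
$$\iint_{\Pi_\tau}a(1-2b)\,\partial_{x_n}W_\mu+\int_{A^\tau}\int_{y_n>\tau}(1-2\chi_F(y))\,\partial_{x_n}W_\mu\,dy\,dx .$$
By the symmetry of $W_\mu$ and \eqref{FTC}, the last integral equals
$$\iint_{\Pi_\tau}a\,\partial_{y_n}W_\mu+\mathcal G(\tau),\qquad
\mathcal G(\tau):=\int_{A^\tau}\int_{\{y_n>\tau\}\setminus F}(\partial_{x_n}+\partial_{y_n})W_\mu\,dy\,dx .$$
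In $\mathcal G$ the derivatives fall only on the weight, so $|\mathcal G(\tau)|\le C\theta P(A^\tau)$. Adding up,
\begin{equation}\label{Fform}
\mathcal F(\tau)=\iint_{\Pi_\tau}\big[-(p-a)(1-2b)\,\partial_{x_n}W_\mu+(a-q)^2\,\partial_{y_n}W_\mu\big]+\mathcal G(\tau).
\end{equation}

We now freeze the weight at height $\tau$. On $\Pi_\tau$, each of $-\partial_{x_n}W_\mu$ and $\partial_{y_n}W_\mu$ differs from $\kappa(z)w(x',\tau)w(y',\tau)$ by at most $C\theta\mathcal R$, where
$$\mathcal R(x,y):=K(z)\big(\min\{1,|z|^{-1}\}+\chi_{B_3}(x)+\chi_{B_3}(y)\big).$$
Moreover,
$$(p-a)(1-2b)+(a-q)^2=(p-q)^2+2(a-p)(b-q).$$
So, with the weight frozen, the integral in \eqref{Fform} is nonnegative by Lemma~\ref{L1}, applied with $t=x_n-\tau$, $t'=\tau-y_n$ and $\omega=w(\cdot,\tau)$. Since $|p-a|\le p+a$ and $(a-q)^2\le a+q$, we obtain
\begin{equation}\label{Flow}
\mathcal F(\tau)\ge-C\theta\iint_{\Pi_\tau}(p+q+a)\,\mathcal R-C\theta P(A^\tau).
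\end{equation}
The function $\varrho(t):=t^{-s}(1+t)^{-1}$ is integrable on $(0,\infty)$, and
$$\int_{y_n<\tau}\mathcal R\,dy\le C\varrho(x_n-\tau),\qquad\int_{x_n>\tau}\mathcal R\,dx\le C\varrho(\tau-y_n).$$
Hence the terms with $p$ and $q$ in \eqref{Flow} are at most $C\int\chi_F(x',\tau)\,dx'$, whose integral in $\tau$ is $C|A|$. The integral in $\tau$ of the term with $a$ is at most
$$C\int_A\int_0^{x_n}\varrho(x_n-\tau)\,d\tau\,dx\le C|A| .$$
Now \eqref{cap2} follows from \eqref{slices} and \eqref{Flow}.
\end{proof}

\section{A remark on Lipschitz solutions}\label{S3}

We will twice use the following consequence of the Lebesgue density theorem:
\begin{equation}\label{null}
\begin{gathered}
\text{the points of $E^c$ that lie on the boundary of some open ball}\\
\text{disjoint from $E^-$ form a null set.}
\end{gathered}
\end{equation}

We also need two known results. The first is \cite[Theorem~5.1]{CRS}, in its one-sided form. Suppose that removing from $F$ subsets of a neighborhood of $x\in\partial F$ does not decrease the $s$-perimeter. Then $F$ satisfies the first implication in \eqref{visc} at $x$. The second is \cite[Theorem~1.1]{FV}: if $E$ minimizes the $s$-perimeter in a ball, and $\partial E$ is locally Lipschitz there, then $\partial E$ is $C^\infty$ in that ball.

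\begin{lemma}\label{L2}
Let $E$ be a viscosity solution near $x_0\in\partial E$, and suppose that near $x_0$ it is the subgraph of a Lipschitz function. Then $E$ minimizes the $s$-perimeter in a small ball centered at $x_0$, and $x_0$ is regular.
\end{lemma}

\begin{proof}
We may assume that $x_0=0$, and that in $B_1$ the set $E$ is a viscosity solution and equals $\{x_n<u(x')\}$, with $u$ an $M$-Lipschitz function. Here constants may also depend on $M$. Put $\eta:=1/(2\sqrt{1+M^2})$. Then
\begin{equation}\label{lip}
\dist(x-te_n,E^-)\ge2\eta t\qquad\text{for }x\in E^+\cap B_{1/2},\ 0<t\le1/4 .
\end{equation}
For small $r$, let $F$ minimize $\Per(\cdot,B_r)$ among the sets that agree with $E$ outside $B_r$; it exists by \cite[Theorem~3.2]{CRS}. We claim that $F=E$, which proves the lemma by \cite[Theorem~1.1]{FV}. By symmetry it suffices to show that $|F\setminus E|=0$.

Consider the condition
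\begin{equation}\label{slide}
\dist(x-te_n,E^-)\ge\eta t\qquad\text{for all }x\in F^+\cap B_{1/2}.
\end{equation}
Since $F^+\subseteq E^+\cup\overline{B_r}$, it holds for $t=r/\eta$, by \eqref{lip}. If it holds for all $t\in(0,r/\eta]$, then $F^+\subseteq E^+$ and we are done. Otherwise we decrease $t$ until a first contact occurs. This gives $t>0$ for which \eqref{slide} holds, with equality at some $x_1\in F^+\cap\overline{B_r}$. Let $y_1=x_1+v\in E^-$ satisfy $|v+te_n|=\eta t$.

The ball $B_{\eta t}(x_1-te_n)$ misses $E^-$ and has $y_1$ on its boundary. The ball $B_{\eta t}(y_1+te_n)$ misses $F^+$ and has $x_1$ on its boundary. By \eqref{lip} we have $x_1\notin E^+$. So, near $x_1$, the set $F$ is contained in $B_r$ up to a null set, and removing subsets of $F$ there is an admissible perturbation. Therefore
\begin{equation}\label{twoH}
\limsup_{\rho\searrow0}\big(H_\rho[F](x_1)-H_\rho[E](y_1)\big)\le0 .
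\end{equation}
On the other hand,
$$H_\rho[F](x_1)-H_\rho[E](y_1)=2\int_{|x-x_1|>\rho}\big(\chi_E(x+v)-\chi_F(x)\big)K(x-x_1)\,dx .$$
Split the kernel by a smooth cutoff, equal to $1$ on $B_{1/8}(x_1)$ and supported in $B_{1/4}(x_1)$. In the far part $F=E$, so moving the translation onto the kernel shows that this part is at least $-Ct$. In the near part the integrand is nonnegative a.e., by \eqref{slide} and \eqref{null}. Moreover $\chi_E(x+v)-\chi_F(x)=1$ on
$$\{r<|x'|<2r,\ u(x')<x_n<u(x')+t/2\},$$
a set of measure $ctr^{n-1}$ contained in $B_{Cr}(x_1)$. Hence the left side of \eqref{twoH} is at least $ctr^{-1-s}-Ct$. This is a contradiction for small $r$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S4}

Since $E^c$ is also stationary, it is enough to prove the first implication in \eqref{visc}. After a rigid motion and a dilation, the point is $0\in\partial E\cap\Omega$ and the ball is $B=B_1(-e_n)$. Removing a null set, we may assume $E\cap \overline B=\emptyset$.

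Let $\mathcal I$ be the inversion in $\partial B$, and put $E^*:=\mathcal I(E)\subseteq B$. The inversion fixes $0$, and it transforms $K(x-y)\,dx\,dy$ into
$$w_*(x)w_*(y)K(x-y)\,dx\,dy,\qquad w_*(x):=|x+e_n|^{s-n}.$$
Thus $E^*$ is stationary near $0$ for the weighted energy, and it lies below the plane $\{x_n=0\}$, which it touches only at $0$. For small $\delta$, the set $\mathcal I(B_\delta)$ lies between $B_{\delta-C\delta^2}$ and $B_{\delta+C\delta^2}$. So the same change of variables gives
\begin{equation}\label{Hinv}
H_\delta[E](0)=\int_{|y|>\delta}\big(1-2\chi_{E^*}(y)\big)w_*(y)K(y)\,dy+O(\delta^{1-s}).
\end{equation}

Fix $\delta$ small and dilate: let $\widetilde E:=E^*/\delta$ and $\widetilde w(x):=w_*(\delta x)$. Put $\widetilde W(x,y):=\widetilde w(x)\widetilde w(y)K(x-y)$. For a Lipschitz field $X$ supported in $B_1$, the derivative at $t=0$ of the weighted energy of $(\mathrm{id}+tX)(\widetilde E)$ is
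\begin{equation}\label{firstvar}
\frac12\iint|\chi_{\widetilde E}(x)-\chi_{\widetilde E}(y)|\,
\Big[\operatorname{div}_x\big(\widetilde W X(x)\big)+\operatorname{div}_y\big(\widetilde WX(y)\big)\Big]\,dx\,dy .
\end{equation}
The bracket is bounded by $C\|X\|_{W^{1,\infty}}\widetilde W$, and it vanishes unless $x$ or $y$ lies in $B_1$. By stationarity, \eqref{firstvar} is zero for smooth $X$. By mollification and dominated convergence, it is zero for Lipschitz $X$ too.

Let $\zeta\in C_c^\infty(B_2;[0,1])$ equal $1$ on $B_1$. For small $\eps>0$ define
$$w:=1+\zeta(\widetilde w-1),\qquad F:=(\widetilde E\cap B_1)\cup\big(\{x_n<-\eps\}\setminus B_1\big).$$
Then $|\nabla w|\le C\delta$. Since $\widetilde E\subseteq B/\delta$, the cap
$$A:=F\cap\{x_n>-\eps\}=\widetilde E\cap\{x_n>-\eps\}$$
is contained in $B_{\rho_\eps}$, where $\rho_\eps:=\sqrt{2\eps/\delta}$; we take $\rho_\eps<1/4$. We have $P(A)<\infty$, and $|A|>0$ because $0\in\partial\widetilde E$. After a translation by $\eps e_n$, we are in the setting of Proposition~\ref{P1} with $\theta=C\delta$. We keep the present coordinates, so the level $\tau$ now ranges over $[-\eps,0]$.

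The pairs $(\widetilde E,\widetilde w)$ and $(F,w)$ agree in $B_1$. Hence, for $\lambda$ near $1$, the weighted energy of $A^\tau_\lambda\cup(\widetilde E\setminus A^\tau)$ in $B_1$ equals, up to a constant independent of $\lambda$,
$$P_w(A^\tau_\lambda)-2L_w(A^\tau_\lambda,F\setminus A^\tau)+\int_{A^\tau_\lambda}\Psi,$$
where
$$\Psi(x):=\widetilde w(x)\int_{|y|>1}\big[(1-2\chi_{\widetilde E})\widetilde w-(1-2\chi_F)w\big](y)\,K(x-y)\,dy .$$
As $w_*$ is locally integrable and bounded at infinity, $\|\Psi\|_{C^1(B_{1/2})}\le C$. The set $A^\tau_\lambda\cup(\widetilde E\setminus A^\tau)$ is the image of $\widetilde E$ under $\mathrm{id}+(\lambda-1)X$, where $X$ is $(x_n-\tau)_+e_n$ times a cutoff equal to $1$ on $B_{1/2}$. So stationarity gives
\begin{equation}\label{balance}
D(\tau)=-\int_{A^\tau}\big(\Psi+(x_n-\tau)\partial_n\Psi\big)\,dx .
\end{equation}

In particular $D(\tau)\le C|A^\tau|$, and \eqref{cap1} yields $P(A^\tau)\le C\int_{A^\tau}(x_n-\tau)^{-s}dx$. Integrating in $\tau$,
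$$\int_{-\eps}^0P(A^\tau)\,d\tau\le C|A| .$$
Then \eqref{cap2} bounds the cost of bending: $D(-\eps)\ge-C\delta|A|$. Using \eqref{balance} again and dividing by $|A|$, we get
\begin{equation}\label{Psi0}
\Psi(0)\le C\delta+C\rho_\eps .
\end{equation}

It remains to compute $\Psi(0)$. Outside $B_1$ the set $F$ is the half-space $\{x_n<-\eps\}$, and $|w-1|\le C\delta$. Hence, by \eqref{Hinv},
$$\Psi(0)=\delta^s\int_{|y|>\delta}(1-2\chi_{E^*})\,w_*K\,dy+O(\delta+\eps)=\delta^sH_\delta[E](0)+O(\delta+\eps).$$
We let $\eps\searrow0$ in \eqref{Psi0} and find $H_\delta[E](0)\le C\delta^{1-s}$ for all small $\delta$. This proves Theorem~\ref{T1}.

\section{Proof of Theorem~\ref{T2}}\label{S5}

We say that $E$ is ``$(\tau,\gamma)$-monotone'' in a set $U$ if
$$\dist(x-\tau e_n,E^-)\ge\gamma\tau\qquad\text{for all }x\in E^+\cap U .$$
The main step is to halve $\tau$ with a small loss in $\gamma$.

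\begin{lemma}\label{L3}
There is $C_0=C_0(n,s)$ with the following property. Let $\gamma\in[3/4,7/8]$, $\delta\in(0,1/8]$ and $N\ge C_0\delta^{-n}$. If $E$ is a viscosity solution in $B_{10N}$ and is $(1,\gamma)$-monotone in $B_{10N}$, then it is $(1/2,\gamma-\delta)$-monotone in $\{0\}$.
\end{lemma}

\begin{proof}
Let $g(x):=\dist(x-e_n/2,E^-)$. By assumption, $g\ge\gamma-1/2\ge1/4$ on $E^+\cap B_{10N}$. Suppose by contradiction that $0\in E^+$ and $g(0)<(\gamma-\delta)/2$.

\smallskip
\emph{The contact.} Fix $\psi\in C^\infty_c(B_1;[0,1])$ with $\psi(0)=1$. Let
$$\phi(x):=\tfrac18+t\,\psi(x/N),$$
where $t$ is the largest number such that $g\ge\phi$ on $E^+\cap B_{10N}$. Then $t>0$ and
$$\tfrac18\le\phi<\tfrac{\gamma-\delta}2,\qquad|\nabla\phi|\le C/N,\qquad|D^2\phi|\le C/N^2 .$$
By compactness, $g(x_0)=\phi(x_0)$ at some $x_0\in E^+\cap\overline{B_N}$. So there is a unit vector $\nu_0$ such that
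$$y_0:=x_0-e_n/2+\phi(x_0)\nu_0\in E^- .$$
The ball $B_{\phi(x_0)}(x_0-e_n/2)$ misses $E^-$ and has $y_0$ on its boundary. Near $x_0$, the set $E^+$ misses $\{x:|x-e_n/2-y_0|<\phi(x)\}$. Since $|\nabla\phi|<1$, this last set has smooth boundary near $x_0$, so it contains a ball with $x_0$ on its boundary. Thus $x_0,y_0\in\partial E$, and \eqref{visc} gives
\begin{equation}\label{ineqs}
\limsup_{\rho\searrow0}H_\rho[E](x_0)\le0\le\liminf_{\rho\searrow0}H_\rho[E](y_0).
\end{equation}

\smallskip
\emph{The bent translation.} We build a map that sends $x_0$ to $y_0$ and is conformal at $x_0$. Let $\xi:=\nabla\phi(x_0)$ and $\lambda:=|\nu_0+\xi|$, so that $|\lambda-1|\le C/N$. Choose a rotation $Q$ with $\lambda Q^T\nu_0=\nu_0+\xi$ and $|Q-I|\le C/N$. The matrix $M:=\lambda Q-I-\nu_0\xi^T$ satisfies $M^T\nu_0=0$ and $|M|\le C/N$. Define
$$T(x):=x-\frac{e_n}2+\phi(x)\,\frac{\phi(x_0)\nu_0+M(x-x_0)}{|\phi(x_0)\nu_0+M(x-x_0)|}.$$
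The denominator is at least $1/8$, because $M(x-x_0)\perp\nu_0$. Therefore
\begin{equation}\label{Tprop}
T(x_0)=y_0,\qquad DT(x_0)=\lambda Q,\qquad|DT-I|\le C/N,\qquad|D^2T|\le C/N^2 .
\end{equation}
In particular $T$ is a diffeomorphism of $\R^n$. For $x\in E^+\cap B_{10N}$, the point $T(x)$ lies on the boundary of the ball $B_{\phi(x)}(x-e_n/2)$, which misses $E^-$. So \eqref{null} gives
\begin{equation}\label{order}
\chi_E\circ T-\chi_E=\chi_G\quad\text{a.e. in }B_{10N},\qquad\text{where }G:=\{x\notin E:\ T(x)\in E\}.
\end{equation}

\smallskip
\emph{The gain.} We claim that
\begin{equation}\label{gain}
|G\cap B_3(x_0)|\ge c\,\delta^n .
\end{equation}
Since $x_0\in E^+\cap E^-$, the $(1,\gamma)$-monotonicity shows that $B_\gamma(x_0-e_n)$ misses $E^-$ and that $B_\gamma(x_0+e_n)$ misses $E^+$. Let $v:=y_0-x_0$, so that $|2v+e_n|=2\phi(x_0)<\gamma-\delta$. The ball $U:=B_{\delta/2}(x_0-2v)$ is then contained in $B_\gamma(x_0+e_n)$. By \eqref{Tprop} we have $|T(x)-x-v|\le C/N$ in $B_{10}(x_0)$. Hence, if $C_0$ is large, the iterates $T^i(U)$ lie in $B_3(x_0)$ for $0\le i\le4$, and
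$$T^4(U)\subseteq B_\delta(x_0+2v)\subseteq B_\gamma(x_0-e_n).$$
So for a.e. $x\in U$ we have $x\notin E$ and $T^4(x)\in E$. This forces $T^i(x)\in G$ for some $0\le i\le3$. The Jacobians of these iterates are close to $1$, and \eqref{gain} follows.

\smallskip
\emph{The cost of bending.} Let $\zeta$ be a smooth radial cutoff with values in $[0,1]$, equal to $1$ in $B_1$ and supported in $B_2$. Put $K_1(z):=\zeta(z/N)K(z)$. The far part of the curvature,
$$h(x):=\int(1-2\chi_E(y))\,(K-K_1)(x-y)\,dy,$$
satisfies $|h|\le CN^{-s}$ and $|\nabla h|\le CN^{-1-s}$. Hence
\begin{equation}\label{far}
|\lambda^sh(y_0)-h(x_0)|\le CN^{-1-s}.
\end{equation}
For the near part we substitute $y=T(x)$. Writing $z=x-x_0$, we get from \eqref{Tprop}
$$\big|\lambda^sK_1(T(x)-y_0)\det DT(x)-K_1(z)\big|\le CN^{-2}|z|K(z)\chi_{B_{3N}}(z),$$
and the right side has integral at most $CN^{-1-s}$. Moreover, $T^{-1}(B_{\lambda\rho}(y_0))$ lies between the balls of radii $\rho\mp C\rho^2$ centered at $x_0$. Replacing it by $B_\rho(x_0)$ therefore causes an error $O(\rho^{1-s})$. Using \eqref{order} and \eqref{far}, we obtain
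$$\lambda^sH_{\lambda\rho}[E](y_0)\le H_\rho[E](x_0)-2\int_{G\setminus B_\rho(x_0)}K_1(x-x_0)\,dx+CN^{-1-s}+C\rho^{1-s}.$$
We let $\rho\searrow0$. By \eqref{ineqs} and \eqref{gain},
$$c\,\delta^n\le CN^{-1-s}\le C\delta^n/C_0,$$
which is impossible if $C_0$ is large.
\end{proof}

We can now prove Theorem~\ref{T2}. By Theorem~\ref{T1}, $E$ is a viscosity solution in $B_1$. Define
$$\tau_k:=2^{-k}\cdot16\eps_0,\qquad\delta_k:=\tau_k^{1/(2n)},\qquad N_k:=C_0\delta_k^{-n}=C_0\tau_k^{-1/2},$$
and
$$\gamma_k:=\frac78-\sum_{j<k}\delta_j,\qquad r_k:=\frac34-10\sum_{j<k}N_j\tau_j .$$
If $\eps_0$ is small, then $\gamma_k\ge3/4$ and $r_k\ge5/8$ for all $k$.

By \eqref{flat}, $E$ is $(\tau_0,\gamma_0)$-monotone in $B_{r_0}$. Suppose that it is $(\tau_k,\gamma_k)$-monotone in $B_{r_k}$. Applying Lemma~\ref{L3} to $(E-x)/\tau_k$ for each $x\in B_{r_{k+1}}$, we see that it is $(\tau_{k+1},\gamma_{k+1})$-monotone in $B_{r_{k+1}}$. Hence $E$ is $(\tau_k,3/4)$-monotone in $B_{5/8}$ for every $k$.

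Consider the open cone $\Gamma:=\{t(-e_n+\xi):t>0,\ |\xi|<3/4\}$. Let $x,y\in B_{5/8}$ with $x\in E^+$ and $y-x\in\Gamma$. For large $k$, the segment from $x$ to $y$ can be divided into equal steps belonging to $B_{3\tau_k/4}(-\tau_ke_n)$. Each step takes a point of $E^+$ to a point outside $E^-$, and such a point is again in $E^+$. Thus $y\notin E^-$.

Consequently, for $x\in\partial E\cap B_{5/8}$, within $B_{5/8}$ the cone $x+\Gamma$ misses $E^-$ and the cone $x-\Gamma$ misses $E^+$. By \eqref{flat}, every vertical segment $\{x'\}\times[-2\eps_0,2\eps_0]$ with $|x'|\le9/16$ meets $\partial E$. So $E$ is the subgraph of a Lipschitz function in $B_{9/16}$, and Lemma~\ref{L2} completes the proof of Theorem~\ref{T2}.

\section{Proof of Theorem~\ref{T3}}\label{S6}

We use the following consequence of the monotonicity formula, the compactness theorem and the clearing-out property proved in \cite[Section~6]{MSW}.

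\smallskip
\emph{Let $E$ be stationary in $\Omega$, let $x_0\in\partial E\cap\Omega$, and let $r_k\searrow0$. Along a subsequence, the sets $E_k:=(E-x_0)/r_k$ converge in $L^1_{\rm loc}(\R^n)$ to a cone $\mathcal C$ which is stationary in $\R^n$ and has $0\in\partial\mathcal C$. Every compact set disjoint from $\partial\mathcal C$ is disjoint from $\partial E_k$ for large $k$.}

\smallskip
We first check that singular points persist in such a blow-up:
\begin{equation}\label{usc}
x_k\in\Sing E_k\ \text{ and }\ x_k\to x\quad\Longrightarrow\quad x\in\Sing\mathcal C .
\end{equation}
Certainly $x\in\partial\mathcal C$. Suppose that $x$ is regular. For small $r$, the points of $\overline{B_r(x)}$ at distance at least $\eps_0r$ from the tangent plane at $x$ form two connected compact sets, disjoint from $\partial\mathcal C$ and lying in opposite phases. For large $k$ they are disjoint from $\partial E_k$, so each lies in one phase of $E_k$. By the $L^1$ convergence, the two phases are again opposite. Thus $E_k$ satisfies \eqref{flat} in $B_r(x)$, after a rigid motion and a dilation. Theorem~\ref{T2} shows that $x_k$ is regular, a contradiction.

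We conclude by Federer's dimension reduction, see \cite[Appendix~A]{S}. Suppose that $\mathcal H^d(\Sing E)>0$ for some $d>n-2$. At $\mathcal H^d$-a.e. point of $\Sing E$, this set has positive upper density with respect to the Hausdorff content $\mathcal H^d_\infty$. Blow up at such a point, along radii that realize the upper density. By \eqref{usc}, we obtain a stationary cone $\mathcal C$ with $\mathcal H^d(\Sing\mathcal C)>0$.

Let $Z$ be the linear space of the directions along which $\mathcal C$ is translation invariant. If $\dim Z\le n-2$, then $\mathcal H^d(Z)=0$, so we can repeat the construction for $\mathcal C$ at a point $x_1\notin Z$. The new cone is invariant along $Z\oplus\R x_1$, and its singular set still has positive $\mathcal H^d$ measure. After finitely many steps we reach a cone with $0$ on its boundary that is invariant along a hyperplane. Such a cone is a half-space and has no singular points. This contradiction shows that $\Sing E$ has dimension at most $n-2$.

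Now let $n=2$, and suppose that singular points $x_k\ne x_0$ converge to $x_0\in\Omega$. Blowing up with $r_k=|x_k-x_0|$, we get from \eqref{usc} a stationary cone with a singular point $x_1\neq0$. A blow-up of this cone at $x_1$ is invariant along $\R x_1$, hence it is a half-plane. This contradicts \eqref{usc}, and Theorem~\ref{T3} is proved.

Finally, we verify that the bound is attained by $E=\{x_1x_2>0\}$, whose singular set is $\Sigma=\{x_1=x_2=0\}$. The reflection in either face exchanges $E$ and $E^c$, so the $s$-mean curvature vanishes on $\partial E\setminus\Sigma$. Hence the first variation, which is \eqref{firstvar} with weight $1$, vanishes for fields supported away from $\Sigma$. A general field can be cut off at distance $\rho$ from $\Sigma$. The discarded part has Lipschitz norm $O(\rho^{-1})$, and it is supported in a bounded piece of the $2\rho$-neighborhood of $\Sigma$, where the $s$-perimeter of $E$ is $O(\rho^{2-s})$. Its contribution is therefore $O(\rho^{1-s})$, and $E$ is stationary in $\R^n$.

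\end{document}
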